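\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\bw}{\mathrm{bw}}

\begin{document}

\title{Minimum Bisection is Hard to Approximate\\ on Unit Disk Graphs\\ and Quasi-Polynomial on Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We prove that \textsc{Min-Bisection} is as hard to approximate on \emph{unit disk graphs} as on general graphs, which strengthens the NP-hardness theorem of D\'iaz and Mertzios. We also prove that on \emph{planar graphs} it can be solved exactly in time $2^{O(\log^5 n)}$. Thus the longstanding question whether the planar problem is NP-hard has a negative answer, unless all of NP can be solved in quasi-polynomial time.
\end{abstract}

\section{Introduction}

Dividing a network into two halves with few links between them is a basic step in divide-and-conquer algorithms, circuit layout, and load balancing. In many applications the network lies in the plane, and it is natural to ask whether its geometry makes this task easier.

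A \emph{bisection} of a graph $G$ with $n$ vertices is a partition of the vertices into two classes with $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ elements. Its \emph{size} is the number of edges between the classes. The \textsc{Min-Bisection} problem asks for a bisection of the smallest size, and we denote this size by $\bw(G)$.

On general graphs the problem is NP-hard~\cite{GJS} and has an $O(\log n)$-approximation~\cite{Racke}. Khot~\cite{Khot} excluded an approximation scheme under a stronger assumption than $\mathrm{P}\neq\mathrm{NP}$, and a recent preprint of Bonnet~\cite{Bonnet} shows that every constant factor is NP-hard to achieve. The problem is fixed parameter tractable in $k=\bw(G)$~\cite{Cygan}. Running time $2^{O(k)}n^{O(1)}$ was obtained for unit disk graphs in~\cite{PSZ}, and very recently for all graphs in~\cite{AKW,Kumabe}. Polynomial algorithms are known for graphs of bounded treewidth~\cite{JKLS} and for grid graphs without holes~\cite{PS,FW}.

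For a long time the complexity was unknown on three classes: unit disk graphs, planar graphs, and grid graphs with arbitrarily many holes. The last two cases are equivalent~\cite{PS}. D\'iaz and Mertzios~\cite{DM} proved NP-hardness on unit disk graphs, and suggested that the planar problem is probably NP-hard too. Their reduction gives no hardness of approximation, as it encodes the answer in an additive term $O(n)$ of a bisection of size $\Theta(n^5)$. To our knowledge the planar case has remained open. The fastest exact algorithm in terms of $n$ takes time $2^{O(\sqrt n)}$, by combining~\cite{JKLS} with planar separators~\cite{LT}. Fox, Klein, and Mozes~\cite{FKM} gave an approximation scheme that relaxes both the size and the balance.

\vspace{0.2cm}
\noindent\textbf{Our contribution.} First we give an approximation-preserving reduction from general graphs to unit disk graphs, even to those whose maximum degree is at most an arbitrarily small fixed power of their number of vertices (Theorem~\ref{udg-thm}). This implies the theorem of~\cite{DM}. Together with~\cite{Bonnet}, it shows that every constant factor is NP-hard to achieve on unit disk graphs. The reduction reuses the tracks, the crowds, and the crossing gadget of~\cite{DM}.

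Our main result is that this hardness does not extend to planar graphs. We solve \textsc{Min-Bisection} on planar graphs exactly and deterministically in time $2^{O(\log^5 n)}$ (Theorem~\ref{main-thm}). This covers grid graphs with holes and triangle-free unit disk graphs.

The algorithm reconstructs the dual cycles that bound an optimal solution, doubling the length of the known pieces in each round. Two candidate pieces with the same ends enclose a region, and we have to choose between them. Given $O(\log n)$ such choices, either two of them conflict directly, or they yield many disjoint small regions which we can optimize recursively. In the latter case two combinations of choices put the same number of vertices on each side, and the more expensive one is not optimal. So we can always exclude one combination, and a halving argument turns this into a short list of ways to make all the choices.

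The halving argument adapts the disambiguation of partial concept classes by Alon, Hanneke, Holzman, and Moran~\cite{AHHM}, with pairs of labels as in~\cite{ABCH}. Working with dual cycles and the weight they enclose is standard~\cite{PP,FKM}, and so is the pigeonhole principle for subset sums (see e.g.~\cite{ES}). We prove what we need from these sources.

\vspace{0.2cm}
\noindent\textbf{Organization of the paper.} Section~\ref{prelim-sec} fixes the notation, and Section~\ref{udg-sec} treats unit disk graphs. In Section~\ref{tests-sec} we show how to discard false claims about an optimal cut of a planar graph. In Section~\ref{planar-sec} we use this to find the cut. Section~\ref{concl-sec} lists what remains open.

\section{Preliminaries and Notation}\label{prelim-sec}

Graphs are simple and undirected, and logarithms have base $2$. For a graph $G=(V,E)$ and $Z\subseteq V$, let $G[Z]$ be the subgraph induced by $Z$, and let $\delta(Z)$ be the set of edges with exactly one end in $Z$. A \emph{coloring} is a map $V\to\{0,1\}$, and a \emph{partial coloring} is such a map on a subset of $V$. A partial coloring \emph{cuts} an edge if it colors both ends, and colors them differently.

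A \emph{unit disk representation} assigns a disk of radius $1$ to each vertex, so that two vertices are adjacent exactly when their centers are at distance at most $2$. A \emph{unit disk graph} is a graph that has such a representation.

A \emph{triangulation} is a graph with $n\geq4$ vertices, embedded in the sphere, all of whose faces are triangles. It has $2n-4$ faces. Every planar graph with $n\ge 4$ vertices can be extended to a triangulation in polynomial time by adding edges. We identify each edge with its dual edge. A set $\Gamma$ of faces is \emph{connected} if it induces a connected subgraph of the dual, and $V(\Gamma)$ is the set of vertices of its faces. We use two standard facts about a triangulation $G$ (see~\cite{Diestel}):
\begin{itemize}
\item[(D1)] An edge set has the form $\delta(Z)$ if and only if it contains an even number of edges of every face.
\item[(D2)] For $\emptyset\ne Z\subsetneq V$, the set $\delta(Z)$ is the edge set of a dual cycle if and only if both $G[Z]$ and $G[V\setminus Z]$ are connected.
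\end{itemize}

\section{Minimum bisection on unit disk graphs}\label{udg-sec}

Fix $\varepsilon>0$ and let $G$ be any graph on the vertices $1,\dots,n$. We assume that $n$ is even, since adding an isolated vertex to a graph of odd order does not change the problem.

\subsection{The unit disk representation of $H_G$}

Put $s=n^3+1$, $q=sn^2+1$, and $\lambda=(10q^2)^{\lceil1/\varepsilon\rceil}$. Let $s_{ii}=q$. For $i\neq j$, let $s_{ij}=s$ if $ij$ is an edge of $G$, and $s_{ij}=1$ otherwise. A \emph{crowd} is a set of disks with a common center. It is \emph{small} if it has $q$ disks, and \emph{large} if it has $q^2$ disks. The graph $H_G$ consists of $n$ rows and $n$ columns:
\begin{itemize}
\item \emph{Row} $i$ has small crowds at $(6j-1,4i)$ and $(6j+1,4i)$ for $1\le j\le n$, and large crowds at $(6j+3,4i)$ for $0\le j\le n$.
\item \emph{Column} $j$ has a \emph{junction}, which is a crowd of $s_{ij}$ disks, at $(6j,4i)$ for $1\le i\le n$. It has large crowds at $(6j,4i+2)$ for $0\le i\le n$, and at $(6j,4n+2+2h)$ for $1\le h\le\lambda$. Its topmost crowd receives $\sum_{i\ne j}(s-s_{ij})<q^2$ additional disks.
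\end{itemize}
The \emph{track} $T_i$ is the union of row $i$ and column $i$. All tracks have the same number of disks.

Within a row or a column, exactly the consecutive crowds are adjacent. Distinct rows are not adjacent, and neither are distinct columns. A crowd of a row and a crowd of a column differ by an odd integer horizontally and by an even integer vertically. Hence the only other adjacencies are between the junction at $(6j,4i)$ and the two small crowds at $(6j\pm1,4i)$. In particular, for $i\neq j$ there are exactly $2qs_{ij}+2qs_{ji}=4qs_{ij}$ edges between $T_i$ and $T_j$.

Each crowd has at most $2q^2$ disks and is adjacent to at most four crowds. So the maximum degree is at most $10q^2\le\lambda^{\varepsilon}\le|V(H_G)|^\varepsilon$.

\subsection{The bisections of $H_G$}

\begin{lemma}\label{track-lem}
A coloring of $H_G$ that cuts fewer than $q^2$ edges is constant on every track.
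\end{lemma}

\begin{proof}
Every crowd, together with a suitable neighboring crowd, forms a clique with more than $q^2$ vertices. Splitting such a clique cuts at least $q^2$ edges, so every crowd is monochromatic. There are at least $q^2$ edges between any two consecutive crowds of a row or a column, and also between the junction at $(6i,4i)$ and the small crowd at $(6i+1,4i)$. These pairs connect all crowds of $T_i$.\qed
\end{proof}

\begin{theorem}\label{udg-thm}
For every fixed $\varepsilon>0$, the unit disk graph $H_G$ and its representation can be computed in polynomial time, $H_G$ has maximum degree at most $|V(H_G)|^\varepsilon$, and
\[
\bw(H_G)=qn^2+4qn^3\,\bw(G).
\]
Moreover, for every $\alpha\geq1$, a bisection of $H_G$ of size at most $\alpha\,\bw(H_G)$ can be turned in polynomial time into a bisection of $G$ of size at most $(1+\frac1n)\alpha\,\bw(G)$.
\end{theorem}

\begin{proof}
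The bisections of $H_G$ that split no track correspond to the bisections of $G$. A bisection of $G$ of size $k$ separates $n^2/4$ pairs of vertices, of which $k$ are edges. So the corresponding bisection of $H_G$ has size
\[
4q\left(sk+\tfrac{n^2}{4}-k\right)=qn^2+4qn^3k .
\]
As $k\le n^2/4$, this is at most $qsn^2<q^2$. By Lemma~\ref{track-lem}, every bisection that splits a track is therefore larger than every bisection that splits none. This proves the formula.

If $\bw(G)=0$, we find an optimal bisection of $G$ by solving a subset sum problem on the sizes of its components. Let $\bw(G)\ge1$. If the given bisection of $H_G$ splits a track, replace it by any bisection that splits none. The corresponding bisection of $G$ has a size $k$ with $qn^2+4qn^3k\le\alpha(qn^2+4qn^3\,\bw(G))$. Hence $k\le\alpha\,\bw(G)+\frac{\alpha}{4n}\le(1+\frac1n)\alpha\,\bw(G)$.\qed
\end{proof}

The formula for $\bw(H_G)$ already implies the theorem of~\cite{DM}. Bonnet~\cite{Bonnet} proves that, for every fixed $r>1$, it is NP-hard to approximate \textsc{Min-Bisection} on general graphs within the factor $r$. Applying this with the factor $2r$ gives the next corollary, which is our only use of~\cite{Bonnet}.

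\begin{corollary}
For all fixed $r>1$ and $\varepsilon>0$, it is NP-hard to approximate \textsc{Min-Bisection} within the factor $r$ on unit disk graphs with $n$ vertices and maximum degree at most $n^\varepsilon$, even if a representation is given.
\end{corollary}

\section{Discarding false claims about an optimal cut}\label{tests-sec}

\subsection{A weighted problem}\label{weighted-subsec}

Our planar algorithm is recursive, so it solves a more general problem. An instance of \textsc{Planar Weighted Cut} consists of a planar graph $G=(V,E)$ with $V=\{v_1,\dots,v_n\}$, integer edge costs $c_e\ge0$, integer vertex costs $p_v$ of any sign, integer weights $w_v\ge0$, a partial coloring $\pi$, and an integer \emph{target}. For a coloring $x$ and $Z\subseteq V$, write $w(x,Z)=\sum_{v\in Z}w_vx(v)$. We call $x$ \emph{feasible} if it extends $\pi$ and $w(x,V)$ equals the target. The task is to find a feasible coloring that minimizes
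\[
f(x)=\sum_{uv\in E}c_{uv}\,|x(u)-x(v)|+\sum_{v\in V}p_v\,x(v),
\]
or to report that none exists. Put $W=\sum_v w_v$ and $N=n+W$.

Instances with $n\le3$ are solved by enumeration. For $n\geq4$ we \emph{normalize} the instance. We add edges of cost $0$ so that $G$ becomes a triangulation, and we fix a \emph{root} $\rho\in V$. Then we multiply all costs by $2^n$ and add $2^{i-1}$ to the cost of $v_i$. An optimum of the new instance is an optimum of the old one. Now all edge costs are multiples of $2^n$, and $p_{v_i}\equiv2^{i-1}\pmod{2^n}$, so distinct colorings have distinct costs.

Until Theorem~\ref{weighted-thm} we fix a normalized instance that has a feasible coloring, and we denote its unique optimum by $x^*$. A \emph{recursive call} solves an instance on an induced subgraph of $G$ with at most $n/2$ vertices and the inherited weights. For now such a call, and any arithmetic operation on costs, counts as one step.

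\subsection{Tests and their regions}

A test presents two incompatible claims about $x^*$. The algorithm does not know whether either is true, and both may be false.

\begin{definition}\label{test-def}
A \emph{test} $\tau$ consists of a connected set of faces $\Gamma_\tau$ (its \emph{support}), a set $Z_\tau\subseteq V\setminus\{\rho\}$, a vertex $r_\tau\in Z_\tau\cap V(\Gamma_\tau)$, two partial colorings $\sigma_\tau^0,\sigma_\tau^1$, and two statements $A_\tau^0,A_\tau^1$ (its \emph{claims}), such that:
\begin{itemize}
\item[(T1)] every edge of $\delta(Z_\tau)$ has both its faces in $\Gamma_\tau$, and is cut by $\sigma_\tau^0$ or by $\sigma_\tau^1$;
\item[(T2)] $\sigma_\tau^0$ and $\sigma_\tau^1$ both color $r_\tau$, and they color it differently;
\item[(T3)] if $A_\tau^b$ is true, then $x^*$ extends $\sigma_\tau^b$.
\end{itemize}
A family of tests is \emph{separated} if, for any two of its tests $\tau,\tau'$ (possibly equal) whose supports share a face, we can find in polynomial time bits $b,b'$ such that $A_\tau^b$ and $A_{\tau'}^{b'}$ are not both true.
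\end{definition}

\begin{lemma}\label{laminar-lem}
Let $\tau,\tau'$ be tests with disjoint supports. Then $Z_\tau$ and $Z_{\tau'}$ are disjoint, or one is a proper subset of the other. If $Z_{\tau'}\subset Z_\tau$, then $r_\tau\notin Z_{\tau'}$.
\end{lemma}

\begin{proof}
By (T1), no face of $\Gamma_{\tau'}$ has an edge in $\delta(Z_\tau)$. Since $\Gamma_{\tau'}$ is connected, one of the sets $Z_\tau$ and $V\setminus Z_\tau$ is disjoint from $V(\Gamma_{\tau'})$. Call it $Y$. In the same way, let $Y'\in\{Z_{\tau'},V\setminus Z_{\tau'}\}$ be disjoint from $V(\Gamma_\tau)$.

An edge of $\delta(Y)$ has both ends in $V(\Gamma_\tau)$, and thus no end in $Y'$. Likewise an edge of $\delta(Y')$ has no end in $Y$. So $\delta(Y\cap Y')=\emptyset$. As $G$ is connected and $Y\ne V$, we get $Y\cap Y'=\emptyset$. The sets $V\setminus Z_\tau$ and $V\setminus Z_{\tau'}$ both contain $\rho$, so $Z_\tau$ and $Z_{\tau'}$ are disjoint or nested. They are distinct, because $\delta(Z_\tau)$ and $\delta(Z_{\tau'})$ are nonempty and disjoint.

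Let $Z_{\tau'}\subset Z_\tau$. The set $V(\Gamma_\tau)$ contains the outer end of an edge of $\delta(Z_\tau)$, and this vertex is not in $Z_{\tau'}$. Hence $Y'=Z_{\tau'}$, and so $r_\tau\notin Z_{\tau'}$.\qed
\end{proof}

\subsection{Excluding one combination of claims}

Fix a separated family $\mathcal T$. A \emph{fact} is a triple $(\tau,b,a)$ with $\tau\in\mathcal T$, $b\in\{0,1\}$, and $a\in\{0,\dots,W\}$. It is \emph{true} if $A_\tau^b$ is true and $w(x^*,Z_\tau)=a$, and \emph{false} otherwise. A \emph{dilemma} is a triple $d=(\tau,a^0,a^1)$ with $\tau\in\mathcal T$ and $a^0,a^1\in\{0,\dots,W\}$. Its two facts are $d^0=(\tau,0,a^0)$ and $d^1=(\tau,1,a^1)$. Put
\[
k=\lceil\log N\rceil,\qquad m=4(k+1).
\]

\begin{lemma}\label{exchange-lem}
Given $m$ dilemmas, we can choose one fact from each, in $N^{O(1)}$ steps, so that at least one chosen fact is false.
\end{lemma}

\begin{proof}
If the tests of two of the dilemmas have intersecting supports, this follows because $\mathcal T$ is separated. So assume that the $m$ supports are pairwise disjoint.

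\smallskip\noindent\emph{The regions.} By Lemma~\ref{laminar-lem}, inclusion of the sets $Z_\tau$ arranges the $m$ tests in a rooted forest. At least $m/2$ nodes have at most one child, and at least $m/4=k+1$ of these have depths of the same parity. For each such node $\tau$, form a \emph{group} consisting of $\tau$ and its child $\tau'$, if there is one. The \emph{region} of the group is $Z_\tau\setminus Z_{\tau'}$, or $Z_\tau$ if there is no child. It contains $r_\tau$ by Lemma~\ref{laminar-lem}. The groups are pairwise disjoint, and so are the regions. At most one region has more than $n/2$ vertices, so we can keep $k$ groups whose regions $R_1,\dots,R_k$ have at most $n/2$ vertices each.

Every edge of $\delta(R_j)$ lies in $\delta(Z_\tau)$ for a test $\tau$ of group $j$. By (T1) and the disjointness of the supports, no edge joins two different regions.

Say that group $j$ has \emph{type} $b$ if $d^b$ is true for each of its one or two dilemmas $d$. In that case $w(x^*,R_j)$ equals a number $a_j^b$ that we know. It is the number in the fact of the parent minus the number in the fact of the child, if there is a child. It suffices to find $\beta\in\{0,1\}^k$ for which the statement ``every group $j$ has type $\beta_j$'' is false, since the facts outside the groups can then be chosen arbitrarily.

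\smallskip\noindent\emph{The local instances.} For each edge $e=uv\in\delta(R_j)$ with $u\in R_j$, use (T1) to fix a test $\tau$ of group $j$ and a bit $b_e$ such that $\sigma_\tau^{b_e}$ cuts $e$. Let $o_e=\sigma_\tau^{b_e}(v)$, so that $\sigma_\tau^{b_e}(u)=1-o_e$. For a coloring $y$ of $R_j$ define
\[
f_j(y)=\sum_{uv\in E(G[R_j])}c_{uv}|y(u)-y(v)|+\sum_{v\in R_j}p_vy(v)
+\sum_{\substack{e=uv\in\delta(R_j)\\ u\in R_j}}c_e|y(u)-o_e| .
\]
Up to an additive constant, the last sum only changes vertex costs. For $b\in\{0,1\}$, let $y_j^b$ minimize $f_j$ among the colorings of $R_j$ that have weight $a_j^b$ and agree on $R_j$ with $\pi$ and with $\sigma_\tau^b$ for all tests $\tau$ of group $j$. Unless these partial colorings contradict each other, finding $y_j^b$ is one recursive call.

If group $j$ has type $b$, then $x^*|_{R_j}$ is one of the colorings considered, by (T3). So if $y_j^b$ does not exist, any $\beta$ with $\beta_j=b$ will do. Assume that all $y_j^b$ exist. By (T2) we have $y_j^0\neq y_j^1$.

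\smallskip\noindent\emph{The exchange.} For $\beta\in\{0,1\}^k$ put
\[
a(\beta)=\sum_{j=1}^k a_j^{\beta_j},\qquad F(\beta)=\sum_{j=1}^k f_j\big(y_j^{\beta_j}\big).
\]
The residue of $F(\beta)$ modulo $2^n$ determines all the colorings $y_j^{\beta_j}$, so $F$ is injective. The regions are disjoint, so $0\le a(\beta)\le W$. Since $W+1<2^k\le 2N$, enumeration finds $\beta,\gamma$ with $a(\beta)=a(\gamma)$ and $F(\beta)>F(\gamma)$. We output $\beta$.

Suppose that every group $j$ has type $\beta_j$. Let $I=\{j:\beta_j\ne\gamma_j\}$, and obtain $x'$ from $x^*$ by recoloring $R_j$ with $y_j^{\gamma_j}$ for all $j\in I$. Then $x'$ extends $\pi$, and it is feasible because $a(\beta)=a(\gamma)$. Consider $j\in I$ and an edge $e=uv\in\delta(R_j)$ with $u\in R_j$. The vertex $v$ lies in no region, so $x'(v)=x^*(v)$. We claim that
\begin{equation}\label{edge-eq}
|x'(u)-x^*(v)|-|x^*(u)-x^*(v)|\ \le\ |x'(u)-o_e|-|x^*(u)-o_e| .
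\end{equation}
If $b_e=\beta_j$, then $x^*(v)=o_e$ by (T3), and equality holds. Otherwise $b_e=\gamma_j$, and so $x'(u)=1-o_e$. Then the right side equals $|x'(u)-x^*(u)|$, and (\ref{edge-eq}) is the triangle inequality.

Multiply (\ref{edge-eq}) by $c_e\geq0$, sum over all these edges, and add the change of cost inside the regions. Using $f_j(x^*|_{R_j})\geq f_j(y_j^{\beta_j})$, we get
\[
f(x')-f(x^*)\le\sum_{j\in I}\Big(f_j\big(y_j^{\gamma_j}\big)-f_j\big(x^*|_{R_j}\big)\Big)\le F(\gamma)-F(\beta)<0 .
\]
This contradicts the optimality of $x^*$.\qed
\end{proof}

\subsection{Discarding one claim of every test}

A function $g:\mathcal T\to\{0,1\}$ \emph{discards} the claim $A_\tau^{g(\tau)}$ of each test $\tau$. We call $g$ \emph{sound} if all the claims it discards are false. The proof of the next lemma follows the halving idea of~\cite{AHHM}.

\begin{lemma}\label{halving-lem}
Given a separated family $\mathcal T$ of $N^{O(1)}$ tests, we can compute in $N^{O(\log^2N)}$ steps a list of functions $\mathcal T\to\{0,1\}$ that contains a sound one.
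\end{lemma}

\begin{proof}
Let $\mathcal D$ be the set of all dilemmas, so $|\mathcal D|=N^{O(1)}$. Apply Lemma~\ref{exchange-lem} once to every $m$-element subset of $\mathcal D$, and call each resulting set of chosen facts \emph{forbidden}. Also call every set $\{d^0,d^1\}$ with $d\in\mathcal D$ forbidden. By Lemma~\ref{exchange-lem}, (T2), and (T3), every forbidden set contains a false fact. A set of facts is \emph{admissible} if it has no forbidden subset. Thus every set of true facts is admissible.

Let $\mathcal F$ be a set of facts. A set $X\subseteq\mathcal D$ is \emph{shattered over} $\mathcal F$ if $\mathcal F\cup\{d^{\beta(d)}:d\in X\}$ is admissible for every $\beta:X\to\{0,1\}$. Let $\Phi(\mathcal F)$ be the number of such sets $X$. A subset of a shattered set is shattered, and no set of size $m$ is shattered. Hence $\Phi(\mathcal F)\le(|\mathcal D|+1)^m$, and $\Phi(\mathcal F)$ can be computed in $N^{O(\log N)}$ steps. If all facts of $\mathcal F$ are true, then the empty set is shattered, so $\Phi(\mathcal F)\ge1$.

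For every dilemma $d$ we have
\begin{equation}\label{phi-eq}
\Phi(\mathcal F\cup\{d^0\})+\Phi(\mathcal F\cup\{d^1\})\le\Phi(\mathcal F).
\end{equation}
Indeed, a set $X$ that is counted by either term on the left is shattered over $\mathcal F$. It does not contain $d$, since $\{d^0,d^1\}$ is forbidden. If $X$ is counted by both terms, then $X\cup\{d\}$ is also shattered over $\mathcal F$.

It follows that for every test $\tau$ there is a bit $b$ such that
\begin{equation}\label{half-eq}
\Phi(\mathcal F\cup\{(\tau,b,a)\})\le\tfrac12\Phi(\mathcal F)\qquad\text{for all }a\in\{0,\dots,W\}.
\end{equation}
Otherwise some $a^0$ violates (\ref{half-eq}) for $b=0$, some $a^1$ violates it for $b=1$, and the dilemma $(\tau,a^0,a^1)$ contradicts (\ref{phi-eq}). Let $g_{\mathcal F}(\tau)$ be the smallest bit satisfying (\ref{half-eq}).

We list $g_{\mathcal F}$ for all sets $\mathcal F$ of at most $h=\lceil m\log(|\mathcal D|+1)\rceil=O(\log^2N)$ facts. This takes $N^{O(\log^2N)}$ steps. To see that one of these functions is sound, start with $\mathcal F=\emptyset$. While $g_{\mathcal F}$ discards some true claim $A_\tau^b$, add the true fact $(\tau,b,w(x^*,Z_\tau))$ to $\mathcal F$. By (\ref{half-eq}), each addition at least halves $\Phi(\mathcal F)$. This number starts at no more than $2^h$ and never drops below $1$. So the process stops after at most $h$ additions, and then $g_{\mathcal F}$ is sound.\qed
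\end{proof}

\section{Minimum bisection on planar graphs}\label{planar-sec}

We keep the normalized instance and its optimum $x^*$. We now design the tests that allow us to recover $x^*$.

\subsection{Tiles, strips, and pieces}

A \emph{tile} is a face together with a non-constant coloring of its three vertices. There are fewer than $12n$ tiles. Going clockwise around a tile, exactly one edge leads from color $1$ to color $0$, and exactly one leads from $0$ to $1$. These are its \emph{entry} edge and its \emph{exit} edge, respectively. A tile $t'$ \emph{follows} a tile $t$ if they lie on different faces, the exit edge of $t$ is the entry edge of $t'$, and both tiles color this edge in the same way.

\begin{definition}
A \emph{strip} is a nonempty sequence $P=(t_1,\dots,t_\ell)$ of tiles on distinct faces, in which each tile follows the previous one and any two tiles agree on their common vertices. We denote its set of faces by $\Gamma(P)$, the partial coloring given by its tiles by $\sigma_P$, and the set of exit edges of $t_1,\dots,t_{\ell-1}$ by $D(P)$. The strip is \emph{closed} if $t_1$ follows $t_\ell$.
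\end{definition}

Thus $D(P)$ is the edge set of a dual path from the first to the last face of $P$. The edges of $t_i$ that belong to $D(P)$ are exactly its entry edge, if $i>1$, and its exit edge, if $i<\ell$.

The coloring $x^*$ defines a tile on every face that is not monochromatic. The two faces at an edge traverse it in opposite directions, so each of these tiles follows exactly one of them and is followed by exactly one. Hence they form disjoint cyclic sequences. Fix a first tile in each sequence. This gives closed strips, which we call the \emph{boundary cycles} of $x^*$.

For $j\ge0$, divide every boundary cycle, starting at its first tile, into blocks of $2^j$ consecutive tiles, where the last block may be shorter. These strips are the \emph{$j$-pieces}. Distinct $j$-pieces share no face. For $j\ge1$, a $j$-piece is a $(j-1)$-piece or a concatenation of two of them. For $J=\lceil\log(2n)\rceil$, the $J$-pieces are the boundary cycles.

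\subsection{Finding the pieces}

For each tile $t$, fix a path $Q_t$ in $G$ from $\rho$ to a vertex of $t$. The \emph{key} of a strip $P=(t_1,\dots,t_\ell)$ is the triple
\[
\big(t_1,\ t_\ell,\ |D(P)\cap E(Q_{t_1})|\bmod2\big).
\]
There are $O(n^2)$ keys. The parity in the key ensures that two strips disagree on the side of their symmetric difference that avoids the root.

\begin{lemma}\label{two-strips-lem}
Let $P\ne P'$ be strips with the same key. Then there is a set $Z\subseteq V\setminus\{\rho\}$ with $\delta(Z)=D(P)\mathbin{\triangle}D(P')$, and a vertex $r\in Z$ that $\sigma_P$ and $\sigma_{P'}$ both color, with different colors.
\end{lemma}

\begin{proof}
The dual paths $D(P)$ and $D(P')$ have the same ends. So $Z$ exists by (D1), after complementing it if necessary.

The two strips end in the same tile and repeat no face, so neither is a prefix of the other. Let $h\ge2$ be the first position at which their tiles $t_h$ and $t_h'$ differ. Both follow $t_{h-1}$. Hence they lie on the same face, have the same entry edge, and differ in the color of the third vertex $r$. Their exit edges are therefore the two different edges of this face at $r$. Neither $t_h$ nor $t_h'$ is the common last tile, as the other strip would then visit this face twice. So both edges at $r$ belong to $\delta(Z)$.

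Each of $t_1,\dots,t_{h-1}$ has the same edges in $D(P)$ as in $D(P')$, and thus has no edge in $\delta(Z)$. So the vertices of these tiles lie all inside or all outside $Z$. Since the keys are equal, the path $Q_{t_1}$ has an even number of edges in $\delta(Z)$. It starts at $\rho\notin Z$, so these vertices lie outside $Z$. They include both ends of the entry edge of $t_h$, and therefore $r\in Z$.\qed
\end{proof}

A set of strips is \emph{thin} if no two of its members have the same key. It is \emph{$j$-complete} if it contains all $j$-pieces.

\begin{lemma}\label{refine-lem}
Given $1\le j\le J$ and a thin set $L$, we can compute in $N^{O(\log^2N)}$ steps a list of thin sets such that, if $L$ is $(j-1)$-complete, then one of them is $j$-complete.
\end{lemma}

\begin{proof}
Let $M$ consist of the members of $L$ and of all strips that are concatenations of two members of $L$. Then $|M|=O(n^4)$. If $L$ is $(j-1)$-complete, then $M$ is $j$-complete.

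For each pair $P^0\ne P^1$ of strips in $M$ with the same key, define a test as follows. Its support is $\Gamma(P^0)\cup\Gamma(P^1)$, which is connected because the strips have the same first face. Its set $Z$ and its vertex $r$ are those of Lemma~\ref{two-strips-lem}. For $b\in\{0,1\}$, its partial coloring $\sigma^b$ is $\sigma_{P^b}$, and its claim $A^b$ is ``$P^b$ is a $j$-piece''. Every edge of $D(P^b)$ is cut by $\sigma_{P^b}$ and has both faces in $\Gamma(P^b)$. So (T1)--(T3) hold.

These tests form a separated family. Indeed, if two supports intersect, then a strip $P$ of the first test shares a face with a strip $P'$ of the second. If $P=P'$, replace $P'$ by the other strip of the second test, which has the same first face. Now $P$ and $P'$ are distinct and share a face, so they are not both $j$-pieces.

Apply Lemma~\ref{halving-lem}. For each function $g$ on its list, output the set obtained from $M$ by deleting every strip whose claim $g$ discards in at least one test. Of any two strips with the same key at least one is deleted, so this set is thin. If $g$ is sound, no $j$-piece is deleted.\qed
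\end{proof}

\subsection{Recovering the coloring}

A $J$-complete set contains all boundary cycles, but it may contain other closed strips as well. One more family of tests deals with these.

Let $C$ be a closed strip. The exit edges of all its tiles form a dual cycle. By (D1) and (D2) this cycle equals $\delta(Z_C)$, where $\rho\notin Z_C$ and both $Z_C$ and $V\setminus Z_C$ induce connected subgraphs. The \emph{rim} of $C$ is the set $B_C=Z_C\cap V(\Gamma(C))$.

In each tile of $C$, exactly the two bichromatic edges belong to $\delta(Z_C)$. So two vertices of a tile lie on the same side of this cut exactly when they have the same color. Consecutive tiles share a bichromatic edge, and hence $\sigma_C$ gives all vertices of $B_C$ the same color, which we call $\chi(C)$. Note also that $B_C$ consists precisely of the vertices of $Z_C$ that have a neighbor outside $Z_C$.

\begin{lemma}\label{recover-lem}
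Given a thin set $L$, we can compute in $N^{O(\log^2N)}$ steps a list of colorings such that, if $L$ is $J$-complete, then one of them is $x^*$.
\end{lemma}

\begin{proof}
For each closed strip $C\in L$ and each $r\in B_C$, define a test $(C,r)$ with support $\Gamma(C)$, set $Z_C$, and vertex $r$. Let $\sigma^0=\sigma_C$, and let $\sigma^1$ color only $r$, with the color $1-\chi(C)$. The claims are
\[
A^0:\ \text{``$C$ is a $J$-piece''},\qquad A^1:\ \text{``$x^*(r)\ne\chi(C)$''}.
\]
Clearly (T1)--(T3) hold. Suppose that the supports of $(C,r)$ and $(C',r')$ intersect. If $C\ne C'$, their two claims $A^0$ are not both true. If $C=C'$, the claim $A^0$ of the first contradicts the claim $A^1$ of the second. So the family is separated.

Apply Lemma~\ref{halving-lem}. For each $g$ on its list, let $\mathcal C$ be the set of closed strips $C\in L$ with $g(C,r)=1$ for all $r\in B_C$. For each $z\in\{0,1\}$ we output the following coloring. A vertex $v$ gets the color $\chi(C)$, where $C\in\mathcal C$ is chosen so that $v\in Z_C$ and $|Z_C|$ is minimum. If there is no such $C$, then $v$ gets the color $z$.

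We show that this coloring is $x^*$ when $L$ is $J$-complete, $g$ is sound, and $z=x^*(\rho)$. In this case $\mathcal C$ contains all boundary cycles, and for every $C\in\mathcal C$ the coloring $x^*$ is equal to $\chi(C)$ on $B_C$. Fix a vertex $v$, and let $K$ be its component in the subgraph induced by the vertices of color $x^*(v)$.

Suppose that $\rho\notin K$, and let $U$ be the component of $G-K$ that contains $\rho$. The set $V\setminus U$ is connected, since every other component of $G-K$ has a neighbor in $K$. By (D2), $\delta(U)$ is a dual cycle. All its edges join $U$ to $K$, so they are cut by $x^*$. Hence this dual cycle comes from a boundary cycle $C_0\in\mathcal C$, and
\[
v\in Z_{C_0}=V\setminus U,\qquad \chi(C_0)=x^*(v).
\]
Consequently, if no $C\in\mathcal C$ has $v\in Z_C$, then $\rho\in K$, and the color $z$ is correct for $v$.

Finally, let $C\in\mathcal C$ satisfy $v\in Z_C$ and $\chi(C)\ne x^*(v)$. Then $K$ avoids $B_C$, so $K\subseteq Z_C\setminus B_C$. In particular $\rho\notin K$, and $U$ and $C_0$ are defined. The set $(V\setminus Z_C)\cup B_C$ is connected, contains $\rho$, and avoids $K$, so it is contained in $U$. Thus $Z_{C_0}\subseteq Z_C\setminus B_C$, which gives $|Z_{C_0}|<|Z_C|$. So our rule does not choose $C$ for $v$, and $v$ receives the color $x^*(v)$.\qed
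\end{proof}

\subsection{The algorithm}

\begin{theorem}\label{weighted-thm}
\textsc{Planar Weighted Cut} can be solved deterministically in time $2^{O(\log^5N)}$ times a polynomial in the input length.
\end{theorem}

\begin{proof}
Instances with $n\le 3$ are solved by enumeration. Otherwise normalize the instance and start with the set of all strips that consist of one tile. This set is thin and $0$-complete. For $j=1,\dots,J$, replace every current set by the list that Lemma~\ref{refine-lem} computes from it. Then apply Lemma~\ref{recover-lem} to every resulting set. Return the cheapest feasible coloring found, or report that none exists if none is found.

By induction on $n$, all recursive calls are answered correctly. If a feasible coloring exists, then by Lemma~\ref{refine-lem} some set is $j$-complete after round $j$, and by Lemma~\ref{recover-lem} the coloring $x^*$ is found. If none exists, the procedures can still be run within the same bounds, since $x^*$ appears only in their analysis. The algorithm then correctly reports infeasibility.

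There are $J+1=O(\log N)$ rounds, and each multiplies the number of branches by $N^{O(\log^2N)}$. So the algorithm takes $N^{O(\log^3N)}$ steps, some of which are recursive calls. A recursive call has at most half as many vertices and no larger total weight. The recursion thus has depth at most $\log n$, and the total number of steps is $N^{O(\log^4N)}=2^{O(\log^5N)}$. Each level of the recursion lengthens the costs by $O(n)$ bits, so all numbers have polynomial length.\qed
\end{proof}

Our main result is the case of unit weights, unit edge costs, zero vertex costs, empty $\pi$, and target $\lfloor n/2\rfloor$.

\begin{theorem}\label{main-thm}
\textsc{Min-Bisection} on planar graphs with $n$ vertices can be solved in time $2^{O(\log^5n)}$. Hence it is not NP-hard, even under polynomial-time Turing reductions, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{O(\log^5n)})$.
\end{theorem}

\begin{corollary}
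The same holds for \textsc{Min-Bisection} on grid graphs with any number of holes and on triangle-free unit disk graphs. It also holds for \textsc{Densest $k$-Subgraph} on planar graphs, that is, for finding $k$ vertices that induce the most edges.
\end{corollary}

\begin{proof}
Grid graphs are planar, and so are triangle-free unit disk graphs~\cite{Breu}. For the last problem, note that $|\delta(S)|-\sum_{v\in S}\deg(v)=-2|E(G[S])|$. So we apply Theorem~\ref{weighted-thm} with unit weights, unit edge costs, $p_v=-\deg(v)$, and target $k$.\qed
\end{proof}

\section{Concluding Remarks}\label{concl-sec}

Unit disk graphs inherit the hardness of approximating \textsc{Min-Bisection} from general graphs, whereas planar graphs admit an exact quasi-polynomial algorithm. In particular, under the Exponential Time Hypothesis, the NP-hardness theorem of~\cite{DM} cannot be extended to planar graphs or to grid graphs with holes. The dependence on the weights in Theorem~\ref{weighted-thm} cannot be dropped, since binary weights encode \textsc{Subset Sum} on a graph without edges.

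Two questions remain. We have not shown that the planar problem is solvable in polynomial time, and enumerating sets of $\Theta(\log n)$ dilemmas is already too slow for that. We also do not know the complexity on unit disk graphs of bounded degree. Theorem~\ref{udg-thm} needs large cliques, while Lemma~\ref{two-strips-lem} needs planar duality.

\end{document}
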